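\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\At}{At}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathfrak X}
\newcommand{\Y}{\mathfrak Y}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbb E}

\begin{document}
\title[Singular fibers and semiregularity]{Singular fibers, approximate deformations and semiregularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the semiregularity theorem for one-parameter projective degenerations with arbitrary central fiber. A semiregular perfect complex, or a semiregular immersion of any codimension, deforms to the smooth fibers exactly when its class is Hodge there. We then replace semiregularity by a weaker condition on a deformation of finite order, which detects every complex that is semiregular on the general fiber. An analytic version produces holomorphic bundles on a single K\"ahler manifold from approximate ones.
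\end{abstract}
\maketitle

\section{Introduction}

Let $\pi\colon\X\to B$ be a flat projective morphism of pure relative dimension $n$ to a smooth complex curve, which is smooth outside the fiber over a point $0\in B$. Let $t$ be a parameter at $0$, and let $X_m\subset\X$ be defined by $t^{m+1}=0$. We assume nothing about $X_0$, which may be reducible and non-reduced.

Let $E_0$ be a perfect complex on $X_0$. Over a small disk $\Delta\ni0$ the space $\X$ retracts onto $X_0$, so $\ch(E_0)$ gives a rational cohomology class on each nearby fiber. We say that it \emph{remains Hodge} if these classes are Hodge for $t\ne0$. We say that an object on $X_m$ \emph{deforms} if it extends over an \'etale neighborhood of $0\in B$. If $E_0$ deforms, then its class is algebraic on the nearby fibers, and hence remains Hodge.

When $X_0$ is smooth, the converse holds for semiregular objects. This is due to Bloch \cite{B} for local complete intersections and to Buchweitz and Flenner \cite{BF} for sheaves. Perry \cite{Pe}, building on Pridham \cite{Pr}, treats complexes, including twisted and equivariant ones. Nishinou \cite{N} proved it for immersions of codimension one, so that the branches of the divisor stay separate. These theorems are the main tool for the variational Hodge conjecture, and they underlie Markman's proof of the Hodge conjecture for abelian fourfolds \cite{M}.

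All of them start from a semiregular object on a smooth variety. However, cycles are most easily written down on singular fibers, and objects on special fibers tend to have extra obstructions. We remove both restrictions. In Section \ref{sec:2} we define a semiregularity map on any $X_0$, with values in the limit of the Hodge bundles of the smooth fibers.

\begin{thm}\label{thm:1}
A semiregular perfect complex $E_0$ on $X_0$ deforms if and only if $\ch(E_0)$ remains Hodge. A semiregular lci immersion $\varphi_0\colon Z_0\to X_0$ of codimension $p$ deforms, as an immersion, if and only if its class $\ch_p(\varphi_{0*}\OO_{Z_0})$ remains Hodge.
\end{thm}

The choice of target matters. If one uses the cohomology of $X_0$ itself, the statement fails already for line bundles (Example \ref{ex}).

The semiregularity map is defined on each $X_a$. We denote it by $\sigma_a$, and call an object \emph{$a$-semiregular} if $t^a\ker\sigma_a=0$. Theorem \ref{thm:1} is the case $a=m=0$ of our main result, which also strengthens the known theorems for smooth families.

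\begin{thm}\label{thm:2}
\begin{enumerate}
\item Let $m\geq2a$, and let $\xi$ be a perfect complex on $X_m$ or an lci immersion into $X_m$. If $\xi$ is $a$-semiregular and its class remains Hodge, then $\xi|_{X_{m-a}}$ deforms.
\item A perfect complex on $\X$ is semiregular on the general fiber if and only if it is $a$-semiregular for some $a$.
\end{enumerate}
\end{thm}

If $\X$ is nonsingular, every perfect complex on the generic fiber extends to $\X$. So every semiregular complex on the generic fiber is then accounted for by a computation of finite order at any chosen point of $B$. The case $a=1$ gives the following.

\begin{cor}\label{cor:3}
Let $E$ be a perfect complex on $X_2$ whose Chern character remains Hodge. Let $\beta\colon\Ext^1(E_0,E_0)\to\Ext^2(E_0,E_0)$ be the Bockstein map defined by $E|_{X_1}$. If $\ker\sigma_0\subset\operatorname{im}\beta$, then $E_0$ deforms.
\end{cor}

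Theorem \ref{thm:2} says that an approximate object can be corrected if its error is smaller than the square of a constant measuring semiregularity. This principle needs no family. Let $X$ be a compact K\"ahler manifold of dimension $n$, and $W$ a Hermitian $C^\infty$ vector bundle with a unitary connection $\nabla=\nabla'+\nabla''$. Write $\|\cdot\|_j$ for the Sobolev norms and $\mathbf H$ for harmonic projection. For a $(0,1)$-connection $D$ on $W$, not necessarily integrable, put
\[
\sigma_D(\psi)=\bigl(\mathbf H\tr(\psi\,[\nabla',D]^{p-1})\bigr)_{p\geq1},\qquad \psi\in A^{0,2}(X,\End W).
\]

\begin{thm}\label{thm:4}
Fix an integer $k>n$ and a number $M>0$. There is $c=c(X,W,\nabla,k,M)>0$ with the following property. Suppose that $\ch(W)$ is a Hodge class, that $\|D-\nabla''\|_{k+1}\leq M$, and that for some $K\geq1$ we have $\|D^2\|_k\leq cK^{-2}$ and
\begin{equation}\label{eq:gap}
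\|\psi\|_0\leq K\bigl(\|D\psi\|_0+\|D^*\psi\|_0+|\sigma_D(\psi)|\bigr)
\end{equation}
for all $\psi\in A^{0,2}(X,\End W)$. Then $W$ admits a holomorphic structure. In particular, $\ch(W)$ is algebraic if $X$ is projective.
\end{thm}

By Hodge theory, \eqref{eq:gap} holds for some $K$ at every semiregular holomorphic structure.

In Section \ref{sec:6} we make semiregularity explicit for semistable fibers. We also show that, for projective families, Nishinou's criterion holds unchanged on any central fiber when $\X$ has rational singularities.

These results are criteria. We do not prove the variational Hodge conjecture in general, and we do not construct new exceptional cycles here.

The proofs in \cite{B,N} differentiate the obstruction with respect to $t$ to lower its order. At a singular fiber only $t\partial_t$ is available, and it does not lower the order. We use instead the Chern--Weil form of a non-integrable superconnection. The link between obstructions and Chern--Simons forms is due to Bandiera, Lepri and Manetti \cite{BLM}; see \cite{C,IM} for earlier related work. Proposition \ref{prop:key} is a logarithmic counterpart of Pridham's formula in derived de Rham cohomology \cite{Pr}. The iteration in Theorem \ref{thm:2} follows the form of Hensel's lemma due to Tougeron \cite{T} and Elkik \cite{E}.

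\section{Semiregularity on singular fibers}\label{sec:2}

By semistable reduction \cite{KKMS}, there are a covering of disks $\Delta'\to\Delta$, $t=s^e$, a manifold $\Y$ with a projective map $\pi'\colon\Y\to\Delta'$, and a map $\rho\colon\Y\to\X$ with the following properties. The fiber $Y=\{s=0\}$ is a reduced simple normal crossing divisor, and $\rho$ identifies the other fibers with those of $\pi$. Put
\[
\Omega^i=\Omega^i_{\Y/\Delta'}(\log Y),\qquad Y_m=\{t^{m+1}=0\}\subset\Y .
\]
We use Steenbrink's theorem (\cite{S}, \cite[Chapter 11]{PS}): the sheaves $R^j\pi'_*\Omega^i$ are locally free and commute with base change, and the Hodge to de Rham spectral sequence of $\Omega^\bullet$ degenerates at $E_1$.

Let $G^p$ be the stalk of $R^{p+1}\pi'_*\Omega^{p-1}$ at $0$. It is a free $\C\{t\}$-module, and
\[
G^p/t^{m+1}G^p=H^{p+1}(Y_m,\Omega^{p-1}|_{Y_m}).
\]
Let $E$ be a perfect complex on $X_m$. For $j\leq m$, write $E_j$ for its derived restriction to $X_j$, and put $T_j(E)=\Ext^2_{X_j}(E_j,E_j)$. The derived pull back $\rho^*E_j$ has an Atiyah class $\At\in\Ext^1_{Y_j}(\rho^*E_j,\rho^*E_j\otimes\Omega^1)$. Define
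\begin{equation}\label{eq:sigma}
\sigma_j^p\colon T_j(E)\to G^p/t^{j+1}G^p,\qquad x\mapsto\frac{1}{(p-1)!}\tr\bigl(\rho^*x\circ\At^{p-1}\bigr),
\end{equation}
and $\sigma_j=(\sigma_j^p)_{p\geq1}$. These maps are $\C[t]$-linear and compatible with lowering $j$.

An \emph{lci immersion} of codimension $p$ is a finite map $\varphi\colon Z\to X_m$, with $Z$ flat over $\C[t]/t^{m+1}$, which locally on $Z$ in the analytic topology is an embedding cut out by a regular sequence of length $p$. Let $\mathcal I=\ker(\varphi^{-1}\OO_{X_m}\to\OO_Z)$. The normal sheaf $\mathcal N=(\mathcal I/\mathcal I^2)^\vee$ is locally free, and $\varphi_*\OO_Z$ is perfect. Put $T_j(\varphi)=H^1(Z_j,\mathcal N|_{Z_j})$. Over the sheaf of rings $\varphi^{-1}\OO_{X_m}$ we have maps
\begin{equation}\label{eq:iota}
\mathcal N\to R\mathcal Hom(\mathcal I,\OO_Z)\to R\mathcal Hom(\OO_Z,\OO_Z)[1].
\end{equation}
Restricting to $X_j$ and applying the exact functor $\varphi_*$ gives $\iota\colon T_j(\varphi)\to T_j(\varphi_*\OO_Z)$. For $\varphi$ we define $\sigma_j=\sigma^p_j\circ\iota$.

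\begin{defn}
A perfect complex or an lci immersion is \emph{$a$-semiregular} if $t^a\ker\sigma_a=0$ in $T_a$. It is \emph{semiregular} if $\sigma_0$ is injective. Its \emph{class} is $\ch(E_0)$, respectively $\ch_p(\varphi_{0*}\OO_{Z_0})$.
\end{defn}

Our results hold for every choice of $\Y$. When $\pi$ is smooth we take $\Y=\X|_\Delta$, and then \eqref{eq:sigma} for $j=0$ is the map of \cite{BF} up to sign.

\section{Calculation of obstructions}

We recall the obstruction theory of complexes (\cite[Section 3]{L}, \cite{SP}). Let $\OO'\to\OO$ be a surjection of sheaves of rings whose kernel $J$ has square zero, and let $E\in D^-(\OO)$. There is a class in $\Ext^2(E,E\otimes^LJ)$ which vanishes exactly when $E$ lifts to $D^-(\OO')$. To compute it, take any bounded above graded flat $\OO'$-module $P$ with an endomorphism $\delta$ of degree one, such that $(P/JP,\delta)$ is a complex representing $E$. Then the class is represented by
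\[
\delta^2\colon P/JP\to JP.
\]
In particular it commutes with pull back, including the passage to the analytic topology. A lift of a perfect complex is perfect.

Let $0\leq j\leq m$. The ideal of $X_m$ in $X_{m+j+1}$ has square zero, and multiplication by $t^{m+1}$ identifies it with $\OO_{X_j}$. So a perfect complex $E$ on $X_m$ has a class $o_j(E)\in T_j(E)$, represented by $\theta$ when $\delta^2=t^{m+1}\theta$.

An lci immersion $\varphi$ into $X_m$ extends locally to $X_{m+j+1}$, by lifting its equations. Two local extensions differ by $t^{m+1}\nu$, with $\nu$ a section of $\mathcal N|_{Z_j}$. These differences define $o_j(\varphi)\in T_j(\varphi)$. For either kind of object, $o_j(\xi)=0$ exactly when $\xi$ extends to $X_{m+j+1}$.

\begin{lem}\label{lem:obs}
\begin{enumerate}
\item If $m\geq2a$, then $o_a(\xi|_{X_{m-a}})=t^a o_a(\xi)$.
\item We have $\iota(o_j(\varphi))=\pm o_j(\varphi_*\OO_Z)$.
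\end{enumerate}
\end{lem}

\begin{proof}
(1) Take the data over $X_{m+a+1}$ which compute $o_a(\xi)$, and restrict them to $X_{m+1}$. They then compute $o_a(\xi|_{X_{m-a}})$. The claim follows from $t^{m+1}\theta=t^{m-a+1}(t^a\theta)$, and likewise for $\nu$.

(2) Put $\OO'=\varphi^{-1}\OO_{X_{m+j+1}}$ and $J=t^{m+1}\OO'$. Since $\varphi$ is finite, $\varphi_*$ is exact and takes flat $\OO'$-modules to flat modules. So we may compute on $Z$.

Let $\mathcal I'\subset\OO'$ be the inverse image of $\mathcal I$. Choose $(P,\delta)$ for $\OO_Z$ in degrees $\leq0$, with $P^0=\OO'$. The obstruction for $\OO_Z$ is represented by
\[
P^{-2}\xrightarrow{\delta^2}J\to J\otimes\OO_Z .
\]
This cocycle also represents the push out of $0\to J\to\mathcal I'\to\mathcal I\to0$ along $J\to J\otimes\OO_Z$. That extension is the pull back to $\mathcal I$ of
\[
0\to J\otimes\OO_Z\to\mathcal I'/\mathcal I'^2\to\mathcal I/\mathcal I^2\to0 .
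\]
The local splittings of the last sequence are the local extensions of $\varphi$, so its class is $\pm o_j(\varphi)$.
\end{proof}

\section{Explicit description of the Chern character}

\begin{prop}\label{prop:key}
Let $E$ be a perfect complex on $X_m$, and let $0\leq j\leq m$. If $\ch_p(E_0)$ remains Hodge, then $\sigma^p_j(o_j(E))=0$.
\end{prop}

\begin{proof}
Put $u=t^{m+1}$ and $v=t^{m+j+2}$, so that $v$ divides $u^2$. Let $\A^{0,\bullet}$ be the Dolbeault complex of the manifold $\Y$. Its terms are flat over $\OO_\Y$ \cite{Mal}.

\emph{Step 1: a superconnection near $Y$.}
As $X_m$ is projective, $E$ is represented by a bounded complex of vector bundles. Let $(V,\delta)$ be its pull back to $Y_m$. Each $V^i\otimes\A^{0,0}$ is locally free of finite rank over the fine sheaf of rings $\A^{0,0}/u$. Since $Y$ is compact, it is the image of an idempotent matrix.

Lift this matrix to a matrix $Q$ of $C^\infty$ functions. Near $Y$ the eigenvalues of $Q$ are close to $0$ or $1$, so
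\[
\frac1{2\pi i}\oint_{|z-1|=1/2}(z-Q)^{-1}dz
\]
is a $C^\infty$ idempotent. It is congruent to $Q$ modulo $u$, because
\[
(z-Q)(z-1+Q)\equiv z(z-1)\pmod u.
\]
We obtain a graded $C^\infty$ vector bundle $W$ on a neighborhood of $Y$, with $W/uW=V\otimes\A^{0,0}$.

Using a partition of unity, lift $\bar\partial$ to a $(0,1)$-connection on $W$ and $\delta$ to an endomorphism of degree one. Let $\E''$ be the resulting operator of total degree one on $\A^{0,\bullet}\otimes W$. Its reduction modulo $u$ is the Dolbeault resolution of $(V,\delta)$. Hence
\[
(\E'')^2=u\theta,\qquad \theta\in\textstyle\bigoplus_b A^{0,b}(\End^{2-b}W).
\]
The module $(\A^{0,\bullet}\otimes W)/v$ is flat over $\OO_\Y/v$, and $\E''$ is $\OO_\Y$-linear. By the previous section, $\theta$ modulo $t^{j+1}$ represents $\rho^*o_j(E)$.

Choose a $(1,0)$-connection $\nabla'$ on $W$ preserving degrees. Put $\E=\nabla'+\E''$ and $\alpha=[\nabla',\E'']$. The image of $\alpha$ among forms with coefficients in $\Omega^1/t^{j+1}$ is the usual Dolbeault representative of $\pm\At$.

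\emph{Step 2: the Chern form.}
The curvature
\[
\E^2=u\theta+\alpha+\nabla'^2
\]
has total degree two, and its three terms have holomorphic form degrees $0$, $1$ and $2$. By \cite{Q}, the supertrace $\omega=\str(\E^{2p})/p!$ is a closed $2p$-form near $Y$ which represents a nonzero constant times $\ch_p(W)$. On $Y$ we have $\ch_p(W)=\rho^*\ch_p(E_0)$.

Expand $(\E^2)^p$ into monomials. A monomial with $b$ factors $u\theta$ and $b'$ factors $\nabla'^2$ has holomorphic degree $p-b+b'$, and it is divisible by $v$ if $b\geq2$. So only $(b,b')=(1,0)$ contributes modulo $v$ and modulo forms of holomorphic degree $\geq p$. By the cyclicity of the supertrace, in this quotient
\begin{equation}\label{eq:CW}
\omega\equiv\frac{u}{(p-1)!}\str(\theta\alpha^{p-1}).
\end{equation}

\emph{Step 3: the Hodge condition.}
Let $\Omega^{<p}=\Omega^\bullet/\Omega^{\geq p}$, and let $H$ be the stalk of $R^{2p}\pi'_*\Omega^{<p}$ at $0$. By Steenbrink's theorem, $H$ is free, $G^p$ is a direct summand of $H$, and
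\[
H/vH=\mathbb H^{2p}(Y,\Omega^{<p}/v).
\]
The map $\C\to\Omega^{<p}$ sends $\rho^*\ch_p(E_0)$ to an element of $H$. Its value at $s\neq0$ is the image of $\ch_p(E_0)$ in $H^{2p}(\pi^{-1}(t),\C)/F^p$, which vanishes by assumption. As $H$ is free, the element is zero.

The map $\C\to\Omega^{<p}/v$ is resolved by the natural map from the $C^\infty$ de Rham complex of $\Y$ to $(\Omega^{<p}\otimes\A^{0,\bullet})/v$. By \eqref{eq:CW}, it follows that $\sigma^p_j(o_j(E))$ lies in the kernel of
\[
G^p/t^{j+1}G^p\xrightarrow{\ u\ }G^p/vG^p\longrightarrow H/vH .
\]
Both maps are injective.
\end{proof}

\section{Proof of the theorems}

\subsection{Degenerations}\label{sec:5.1}

\begin{proof}[Proof of Theorem \ref{thm:2}(1)]
By Proposition \ref{prop:key}, and by Lemma \ref{lem:obs}(2) in the case of an immersion, $o_a(\xi)\in\ker\sigma_a$. Lemma \ref{lem:obs}(1) then gives
\[
o_a(\xi|_{X_{m-a}})=t^ao_a(\xi)=0 .
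\]
So there is an object $\xi^{(m+1)}$ over $X_{m+1}$ which agrees with $\xi^{(m)}=\xi$ over $X_{m-a}$. Since $m-a\geq a$, it is again $a$-semiregular, and its class is unchanged. Repeating this, we obtain objects $\xi^{(l)}$ over $X_l$ for all $l\geq m$. Their restrictions $\xi^{(l)}|_{X_{l-a}}$ form a formal deformation of $\xi|_{X_{m-a}}$.

By Grothendieck's existence theorem, the formal deformation comes from an object over $\C[[t]]$. For an immersion we apply the theorem to the finite algebras $\varphi_*\OO_Z$; for complexes see \cite[Section 3.6]{L}. This object descends to a finitely generated $\OO_{B,0}$-subalgebra $S\subset\C[[t]]$, as a perfect complex or as a finite map with $S$-flat source.

By Artin approximation \cite{A}, there is an $\OO_{B,0}$-algebra map from $S$ to the henselization of $\OO_{B,0}$ which agrees with the inclusion modulo $t^{m-a+1}$. Pulling back, we get an extension of $\xi|_{X_{m-a}}$ over an \'etale neighborhood of $0$. Being an lci immersion is an open condition in a flat family. By properness, it holds after shrinking the neighborhood.
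\end{proof}

Taking $a=m=0$ proves Theorem \ref{thm:1}.

\begin{proof}[Proof of Theorem \ref{thm:2}(2)]
Let $E$ be perfect on $\X$, and let $C$ be the analytic stalk of $R\pi_*R\mathcal Hom(E,E)$ at $0$. It is a perfect complex of $\C\{t\}$-modules, and its formation commutes with base change. Put $T=H^2(C)$ and $G=\bigoplus_pG^p$.

Formula \eqref{eq:sigma}, applied over $\Delta$, defines $\sigma\colon T\to G$. At a general $t$ it is the semiregularity map of the fiber, repeated $e$ times. So $E$ is semiregular on the general fiber exactly when $\ker\sigma$ is torsion. For each $j$ we have an exact sequence
\[
0\to T/t^{j+1}T\to T_j(E)\to H^3(C)[t^{j+1}]\to0,
\]
and $\sigma_j$ restricts to $\sigma$ modulo $t^{j+1}$ on the first term.

Suppose that $\ker\sigma$ is torsion. By the theory of elementary divisors, the kernels of $T/t^{j+1}T\to G/t^{j+1}G$ are killed by a power $t^b$ independent of $j$. Let $t^{b'}$ kill the torsion of $H^3(C)$. Then $t^{b+b'}\ker\sigma_j=0$ for all $j$, so $E$ is $(b+b')$-semiregular.

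Suppose that $\ker\sigma$ is not torsion. Since $G$ is free, $\ker\sigma$ is a direct summand of $T$, so it contains a generator of a free summand of $T$. For every $a$, the image of this generator lies in $\ker\sigma_a$ and is not killed by $t^a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3}]
The triangle $E_0\xrightarrow{t}E_1\to E_0$ gives an exact sequence
\[
\Ext^1(E_0,E_0)\xrightarrow{\beta}T_0(E)\xrightarrow{i}T_1(E)\xrightarrow{r}T_0(E),
\]
in which $i\circ r$ is multiplication by $t$. If $x\in\ker\sigma_1$, then $r(x)\in\ker\sigma_0\subset\operatorname{im}\beta$, so $tx=0$. Now apply Theorem \ref{thm:2} with $a=1$ and $m=2$.
\end{proof}

\subsection{A single K\"ahler manifold}

\begin{proof}[Proof of Theorem \ref{thm:4}]
We use Newton's method. The letter $C$ denotes constants depending only on $X,W,\nabla,k$ and $M$. Put
\[
F=D^2,\qquad \varepsilon=\|F\|_k,\qquad \alpha=[\nabla',D],\qquad \sigma=\sigma_D,
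\]
and assume $K^2\varepsilon\leq1$.

As $k>n$, multiplication $H^k\times H^j\to H^j$ is bounded for $0\leq j\leq k$. On $\End W$-valued $(0,\bullet)$-forms we have the elliptic estimate
\begin{equation}\label{eq:ell}
\|\psi\|_{j+1}\leq C\bigl(\|(D+D^*)\psi\|_j+\|\psi\|_0\bigr),\qquad 0\leq j\leq k,
\end{equation}
and its second order analogue for $\square=DD^*+D^*D$.

We need three estimates on $\sigma$:
\begin{equation}\label{eq:three}
\|\sigma^*z\|_k\leq C|z|,\qquad \|(\sigma D)^*z\|_{k-1}\leq C\varepsilon|z|,\qquad |\sigma(F)|\leq C\varepsilon^2 .
\end{equation}
The first holds because $\|\alpha\|_k\leq C$. For the second, $\mathbf H\bar\partial=0$ gives
\[
\mathbf H\tr(Dx\cdot\alpha^{p-1})=\pm\mathbf H\tr\bigl(x\cdot D(\alpha^{p-1})\bigr),
\]
and the Bianchi identity gives $D\alpha=-\nabla'F$. For the third, the closed form $\tr(F+\alpha+\nabla'^2)^p$ has a class of type $(p,p)$. So its $(p-1,p+1)$-component has zero harmonic part. That component is $p\tr(F\alpha^{p-1})$ plus terms with at least two factors $F$.

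By \eqref{eq:gap}, the self-adjoint operator $\square+\sigma^*\sigma$ on $(0,2)$-forms is injective. It is elliptic up to a term of finite rank, hence invertible. Solve $(\square+\sigma^*\sigma)\psi=F$, and put
\[
x=D^*\psi,\qquad y=D\psi,\qquad z=\sigma(\psi).
\]
Pairing the equation with $\psi$ and using \eqref{eq:gap}, we obtain
\[
\|x\|_0+\|y\|_0+|z|\leq CK\varepsilon,\qquad \|\psi\|_0\leq CK^2\varepsilon .
\]
Since $\square\psi=F-\sigma^*z$, it follows that $\|\psi\|_{k+2}\leq CK^2\varepsilon$. Next,
\[
(D+D^*)(x+y)=F-\sigma^*z+(\operatorname{ad}F)^*\psi+[F,\psi].
\]
The last two terms have $H^k$-norm at most $CK^2\varepsilon^2\leq C\varepsilon$. So \eqref{eq:ell} gives
\[
\|x\|_{k+1}+\|y\|_{k+1}\leq CK\varepsilon .
\]

Consider $\eta=F-Dx=D^*y+\sigma^*z$. Using $DF=0$, we have
\begin{gather*}
D\eta=-[F,x],\qquad D^*\eta=(\operatorname{ad}F)^*y+(\sigma D)^*z,\\
\sigma(\eta)=\sigma(F)-\sigma(Dx).
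\end{gather*}
By \eqref{eq:three}, each of $\|D\eta\|_{k-1}$, $\|D^*\eta\|_{k-1}$ and $|\sigma(\eta)|$ is at most $CK\varepsilon^2$. Then \eqref{eq:gap} and \eqref{eq:ell} give $\|\eta\|_k\leq CK^2\varepsilon^2$. The connection $D_1=D-x$ has $D_1^2=\eta+x\wedge x$, and therefore
\begin{equation}\label{eq:step}
\|D_1-D\|_{k+1}\leq CK\varepsilon,\qquad \|D_1^2\|_k\leq CK^2\varepsilon^2 .
\end{equation}

Changing $D$ by a form of $H^{k+1}$-norm $d\leq1$ changes the expression in parentheses in \eqref{eq:gap} by at most $Cd\|\psi\|_0$. So there is $c_1\in(0,1]$, independent of $K$, such that \eqref{eq:gap} holds with $2K$ on the ball of radius $c_1/K$ around $D$. On this ball, \eqref{eq:step} applies with $M+1$ and $2K$ in place of $M$ and $K$.

For $c$ small, induction now shows that the iterates $D_i$ stay in the ball and satisfy
\[
\|D_i^2\|_k\leq2^{-i}\varepsilon,\qquad \|D_{i+1}-D_i\|_{k+1}\leq 2^{-i}Cc/K .
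\]
They converge in $H^{k+1}$ to a connection $D_\infty$ with $D_\infty^2=0$. Its coefficients have H\"older continuous first derivatives, so the integrability theorem \cite{NW} applies and makes $W$ holomorphic.
\end{proof}

\section{Criteria for semiregularity}\label{sec:6}

In two situations the hypothesis for immersions can be checked on $X_0$ alone.

\subsection{The semistable case}

Suppose that $\X$ is nonsingular and that $X_0$ is a reduced simple normal crossing divisor. Take $\Y=\X|_\Delta$, and write $\Omega^i$ also for its restriction to $X_0$. Then $\Omega^n=\omega_{X_0}$.

Let $\varphi\colon Z\to X_0$ be an lci immersion of codimension $p$. We do not require it to be transverse to the singular locus. The differential gives $\epsilon\colon\mathcal N^\vee\to\varphi^*\Omega^1$. Wedge product with $\wedge^{p-1}\epsilon$ defines
\begin{equation}\label{eq:dual}
H^{n-p-1}(X_0,\Omega^{n-p+1})\to H^{n-p-1}(Z,\omega_Z\otimes\mathcal N^\vee).
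\end{equation}

\begin{prop}
The immersion $\varphi$ is semiregular if and only if \eqref{eq:dual} is surjective.
\end{prop}

\begin{proof}
By \eqref{eq:sigma} and \eqref{eq:iota}, the map $\sigma_0$ is induced by an element of
\[
\Ext^p(\varphi_*\mathcal N,\Omega^{p-1})=\Hom(\wedge^{p-1}\mathcal N^\vee,\varphi^*\Omega^{p-1}).
\]
The equality is duality for $\varphi$, and it shows that the element can be computed locally on $Z$.

Resolve a branch by the Koszul complex of $f_1,\dots,f_p$, whose differential is $\sum f_i\kappa_i$ with $\kappa_i$ the contractions. Up to sign, $\At=\sum df_i\,\kappa_i$, and a section $\nu$ of $\mathcal N$ acts by $\sum\nu(f_i)\kappa_i$. The trace with supports sends $\kappa_1\cdots\kappa_p$ to the local cohomology class $\pm[1/f_1\cdots f_p]$. So $\nu$ is sent to
\[
\pm\Bigl[\sum_i(-1)^i\nu(f_i)\,df_1\wedge\cdots\widehat{df_i}\cdots\wedge df_p\Big/f_1\cdots f_p\Bigr].
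\]
Thus the element is $\pm\wedge^{p-1}\epsilon$, and Serre duality identifies the transpose of $\sigma_0$ with \eqref{eq:dual} up to sign.
\end{proof}

For smooth $X_0$ this is the condition used in \cite{B,N}.

\subsection{The case of divisors}

\begin{thm}
Suppose that $\X$ has rational singularities. Let $\varphi_0\colon Z_0\to X_0$ be an lci immersion of codimension one such that
\[
H^{n-2}(X_0,\omega_{X_0})\to H^{n-2}(Z_0,\varphi_0^*\omega_{X_0})
\]
is surjective. Then $\varphi_0$ deforms if and only if its class remains Hodge.
\end{thm}

\begin{proof}
Necessity is clear. Suppose that the class remains Hodge, and let $\varphi$ extend $\varphi_0$ over $X_m$. The product of the equations $f_i$ of its branches defines a Cartier divisor, with line bundle $L$. The class of $\varphi_0$ is $c_1(L_0)$.

We first show that $L$ extends to $\X|_\Delta$. On a resolution of $\X$, the higher direct images of the canonical sheaf on $B$ are torsion free \cite{K}. By duality and the rationality of the singularities, all $R^i\pi_*\OO_\X$ are locally free. The image of $c_1(L_0)$ in $\Gamma(\Delta,R^2\pi_*\OO_\X)$ vanishes for $t\ne0$, so it is zero. Hence $c_1(L_0)$ is the class of a line bundle on $\X|_\Delta$. On $X_m$ this bundle differs from $L$ by the exponential of an element of $H^1(X_m,\OO_{X_m})$. That element lifts, again by local freeness, so $L$ extends.

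The map $\nu\mapsto\sum\nu(f_i)/f_i$ from $\varphi_{0*}\mathcal N$ to $L_0/\OO_{X_0}$, followed by the coboundary, gives
\[
\tau\colon H^1(Z_0,\mathcal N)\to H^2(X_0,\OO_{X_0}).
\]
The first map takes $o_0(\varphi)$ to the obstruction for the divisor, and the coboundary takes this to the obstruction for $L$. So $\tau(o_0(\varphi))=0$.

The map $\tau$ is induced by the trace $\varphi_{0*}\varphi_0^!\OO_{X_0}\to\OO_{X_0}$, and $X_0$ is Cohen--Macaulay. Hence $\tau$ is Serre dual to the map in the statement, and is injective. Therefore $\varphi$ extends to $X_{m+1}$. We conclude as in Section \ref{sec:5.1}.
\end{proof}

\begin{cor}
Suppose that $n=2$, that $\X$ has rational singularities, and that $\omega_{X_0}$ is trivial. Then every lci immersion of a connected reduced curve into $X_0$ deforms, provided that its class remains Hodge.\qed
\end{cor}

Finally, we show that on a general singular fiber the cohomology of $X_0$ cannot replace the target of \eqref{eq:sigma}.

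\begin{ex}\label{ex}
Let $\mathcal C$ be a flat family of twisted cubics whose central fiber $C_0$ is a nodal plane cubic with an embedded point \cite[III.9.8.4]{H}. There is a nonzero nilpotent $f\in H^0(C_0,\OO_{C_0})$, while every function on $\mathcal C|_\Delta$ comes from $\Delta$. Let $A$ be an elliptic curve, let $0\neq h\in H^1(A,\OO_A)$, and put $\X=\mathcal C\times A$.

By the K\"unneth formula, $f\otimes h\in H^1(X_0,\OO_{X_0})$ is not in the image of $H^1(\X|_\Delta,\OO_\X)$. Since $H^i(\X|_\Delta,\mathbb Z)=H^i(X_0,\mathbb Z)$ for all $i$, the exponential sequence shows that the line bundle $L_0=\exp(f\otimes h)$ does not deform. Yet $c_1(L_0)=0$, and the trace $\Ext^2(L_0,L_0)\to H^2(X_0,\OO_{X_0})$ is an isomorphism.
\end{ex}

\end{document}
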